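\documentclass[10pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\E}{\mathbb{E}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\mult}[1]{\left\|#1\right\|_{\mathrm{mult}}}
\newcommand{\fef}[1]{\left\|#1\right\|_{\mathrm{F}}}

\title{Fefferman's multiplier theorem for $H^1(\T\times\T)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{deff}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\begin{document}
\maketitle

\begin{abstract}
We prove that a nonnegative double sequence multiplies the Hardy space on the bidisc into $\ell^1$ exactly when its sums over the cells of rectangular grids are uniformly square summable. This extends a theorem of C.~Fefferman to two variables. It follows that Nehari's theorem, which fails on the bidisc in general, holds for Hankel matrices with nonnegative entries, and that every $H^1$ function is majorized coefficientwise by the square of an $H^2$ function. The proof rests on a John--Nirenberg inequality on level sets of functions with small Wiener norm, which we derive from a Freiman type theorem. For the dyadic product Hardy space the corresponding statement is false.
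\end{abstract}

\tableofcontents
\newpage

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}
We are going to compare two ways of measuring a double sequence. Below $\N=\{0,1,2,\ldots\}$ and $H^p(\T\times\T)$ consists of the functions in $L^p(\T^2)$ with spectrum in $\N^2$.

\begin{deff} For $\lambda:\N^2\to[0,\infty)$ let $\mult{\lambda}$ be the best constant in the inequality
\[\sum_{n\in\N^2}\lambda_n|\wh f(n)|\leq \mult{\lambda}\|f\|_1,\qquad f\in H^1(\T\times\T).\]
The Fefferman norm of $\lambda$ is
\[\fef{\lambda}=\sup_{d_1,d_2\geq1}\Biggl(\sum_{m_1,m_2\geq 1}\Biggl(\sum_{n\in I(d_1,m_1)\times I(d_2,m_2)}\lambda_n\Biggr)^2\Biggr)^{\frac12},\]
where $I(d,m)=\{n\in\N: md\leq n+1<(m+1)d\}$ and all parameters are integers.\end{deff}

In one variable these norms are equivalent by a theorem of C.~Fefferman, which contains Hardy's inequality and, by duality, Paley's. Our main result, Theorem \ref{main}, is that they are equivalent in two variables as well. One could expect the opposite. The norm $\fef{\cdot}$ comes from testing on rectangles, while the dual of $H^1(\T\times\T)$ is described by a condition on arbitrary open sets \cite{CF}, which cannot be reduced to rectangles \cite{Carleson}. For Walsh series the equivalence does break down, so a proof has to use the arithmetic of $\Z^2$.\par
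Section 1 collects the tools: elementary facts about polynomials that are both positive and positive definite, and two lemmas on progressions, one of which is based on a theorem of Sanders \cite{Sanders}. In Section 2 we state the main theorem, reduce it to an $L^2$ estimate and deduce its consequences for Hankel matrices and factorization. Section 3 contains the John--Nirenberg type inequality on which everything depends. In Section 4 we apply it to obtain the $L^2$ estimate. The dyadic counterexample is given in Section 5, and Section 6 lists what remains open.

\section{Doubly positive polynomials and progressions}

The letters $C,c$ stand for positive absolute constants which may change from line to line, and $\lesssim$, $\gtrsim$, $\sim$ hide such constants. We take $\T=\R/\Z$, denote points of $\T^2$ by $z=(x,y)$ and put $e_\xi(z)=\exp(2\pi i\langle\xi,z\rangle)$. All polynomials are trigonometric.\par
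Elements of $\N^2$ will serve as \emph{levels}. They are ordered coordinatewise, with join $\vee$ and meet $\wedge$. We write $|J|=|J_1|+|J_2|$, $J+\gamma=(J_1+\gamma,J_2+\gamma)$ and $J^-=(J-1)\vee(0,0)$. Let
\[B_J=\{\xi\in\R^2:|\xi_1|\leq 2^{J_1-1},\ |\xi_2|\leq 2^{J_2-1}\}\]
and let $\ell(\xi)$ be the least level $J$ with $\xi\in B_J$. We put
\[a_J(h)=\sum_{\xi\in B_J}|\wh h(\xi)|,\qquad b_J(h)=\sum_{\xi-\xi'\in B_J}|\wh h(\xi)||\wh h(\xi')|.\]
Thus $a_J(|h|^2)\leq b_J(h)$, with equality if $\wh h\geq0$.\par
A rectangle of shape $J$ has sides $2^{-J_1}$ and $2^{-J_2}$. The dyadic rectangles of this shape generate a sigma-algebra $\mathcal F_J$, with conditional expectation $\E_J=\E^1_{J_1}\E^2_{J_2}$. The dyadic grid is allowed to be translated by any vector. By $K_j$ we denote the Fej\'er kernel with coefficients $(1-2^{-j}|n|)_+$, and $K_J=K_{J_1}\otimes K_{J_2}$. Note that $\wh{K_J}\geq\frac14$ on $B_J$ and that the spectrum of $K_{J^-}$ lies in $B_J$. A polynomial $F$ is \emph{doubly positive} if $F\geq0$ and $\wh F\geq0$.

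\begin{lem}\label{basic} (i) The average of a polynomial $f\geq0$ over any rectangle of shape $J$ is $\lesssim a_J(f)$.\\
(ii) If $F$ is doubly positive, then $a_{J+1}(F)\sim a_J(F)\sim\int K_JF$. In particular $b_{J+1}(h)\sim b_J(h)$ for every polynomial $h$.\end{lem}
\textit{Proof.} Part (i) holds because $K_{J^-}\gtrsim 2^{|J|}$ on the rectangle of shape $J$ centred at $0$. For (ii), note that for every $\zeta\in\Z^2$
\[\sum_\xi\wh{K_{J^-}}(\xi-\zeta)\wh F(\xi)=\int K_{J^-}F\,\overline{e_\zeta}\leq\int K_{J^-}F\leq a_J(F).\]
Summing over boundedly many $\zeta$ we get $a_{J+1}(F)\lesssim a_J(F)$. Finally $\frac14a_J(F)\leq\int K_JF\leq a_{J+1}(F)$.

\begin{deff} A family $(F_k)$, indexed by levels $k\leq(N,N)$, is called admissible if each $F_k$ is doubly positive with spectrum in $B_k$, and the sums $G_J=\sum_{k\geq J}F_k$ satisfy
\[a_J(G_J)\leq1\quad\text{for all }J.\]
We denote by $X_N$ the supremum of $b_J(G_J)$ over all such families and all $J$.\end{deff}
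The coefficients of each $F_k$ add up to at most $1$, so $X_N\leq(N+1)^4$.

\begin{lem}\label{tails} Let $(F_k)$ be admissible, $J\leq J'$ and $\gamma\in\N$. Then\\
(i) the sum of $\wh{G_J}(\xi)$ over all $\xi$ with $\ell(\xi)\vee J=J'$ is at most $1$,\\
(ii) $b_{J+\gamma}(G_J)\lesssim(1+\gamma)^4X_N$.\end{lem}
\textit{Proof.} If $\ell(\xi)\vee J=J'$, $k\geq J$ and $\wh{F_k}(\xi)\neq0$, then $k\geq J'$. Hence the sum in (i) is at most $a_{J'}(G_{J'})$.\par
For (ii), write $G_J=\sum_{J\leq J'\leq J+\gamma}H_{J'}$, where $H_{J'}$ collects the $F_k$ with $k\wedge(J+\gamma)=J'$. If $J'_i<J_i+\gamma$, then all these $k$ have $k_i=J'_i$. Therefore $b_{J+\gamma}(H_{J'})\leq b_{J'+1}(G_{J'})\lesssim X_N$. It remains to integrate the inequality $G_J^2\leq(1+\gamma)^2\sum H_{J'}^2$ against $K_{J+\gamma}$.\par
\medskip
By a \emph{progression} of rank $r$ we mean a symmetric convex body $D\subset\R^r$ together with a linear map $\phi=(\phi_1,\phi_2):\R^r\to\R^2$ sending $\Z^r$ into $\Z^2$. For a level $J$ we put
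\[D_J=D\cap\phi^{-1}(B_J),\qquad Q_J=D_J\cap\Z^r,\qquad n(J)=|Q_J|,\qquad V_J=\mathrm{span}\,Q_J.\]
For any symmetric convex body $D$ and $t\geq1$, the body $tD$ can be covered by $(4t+1)^r$ translates of $\frac12D$, and so
\begin{equation}\label{cover}|tD\cap\Z^r|\leq(4t+1)^r|D\cap\Z^r|.\end{equation}
We quote the Balog--Szemer\'edi--Gowers theorem and the Pl\"unnecke--Ruzsa inequality from \cite{TV}, and the case $\Z^2$ of \cite[Theorem 1.1]{Sanders}.

\begin{thm}\label{additive} Let $A\subset\Z^2$ be finite and nonempty, and let $K\geq3$.\\
(i) If the equation $\xi^1+\xi^2=\xi^3+\xi^4$ has at least $|A|^3/K$ solutions in $A$, then some $A'\subset A$ satisfies $|A'|\geq K^{-C}|A|$ and $|A'+A'|\leq K^C|A'|$.\\
(ii) If $|A+A|\leq K|A|$, then $|3A-2A|\leq K^5|A|$. Moreover there is a progression $(D,\phi)$ of rank at most $C\log^6K$ such that $\phi$ maps $D\cap\Z^r$ injectively into $2A-2A$ and $|D\cap\Z^r|\geq\exp(-C\log^7K)|A|$.\end{thm}

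Such results were applied to functions of small Wiener norm by Green and Sanders \cite{GS}. We need a version which keeps track of all levels at once.

\begin{lem}\label{structure} Let $M\geq3$. Suppose that a polynomial $h$ satisfies $|h|\geq1$ on a set $S$ of measure $\delta>0$, and that $\sum|\wh h(\xi)|\leq M$ and $\|h\|_2^2\leq M\delta$. Then, with $T=C\log^7M$, there are a set $P\subset S$ of measure at least $\delta/(8M)$ and a progression of rank at most $T$ such that for all $J$
\[\E_J\one_P\leq e^T\delta\,n(J),\qquad \delta\,n(J)\leq e^Tb_J(h).\]\end{lem}
\textit{Proof.} Let $\varphi=\one_S\,h/|h|$. Then $\sum|\wh h||\wh\varphi|\geq\delta$, $|\wh\varphi|\leq\delta$ and $\sum|\wh\varphi|^2=\delta$. Put
\[A=\{\xi:|\wh\varphi(\xi)|\geq\delta/(4M),\ |\wh h(\xi)|\geq\delta/(64M^2)\}.\]
The frequencies violating the first condition contribute at most $\delta/4$ to $\sum|\wh h||\wh\varphi|$. So do those violating only the second, as there are at most $16M^2/\delta$ of them. Hence $\delta/2\leq\delta|A|^{1/2}\|h\|_2$, which gives $|A|\geq1/(4M\delta)$. For $A_0\subset A$ the polynomial $g_{A_0}=\sum_{\xi\in A_0}e_\xi\,\wh\varphi(\xi)/|\wh\varphi(\xi)|$ satisfies
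\begin{equation}\label{corr}\int_S|g_{A_0}|\geq\frac{\delta|A_0|}{4M}.\end{equation}
By H\"older's inequality $\|g_A\|_4^4\geq\delta|A|^4(4M)^{-4}\geq|A|^3(4M)^{-5}$, and the left-hand side does not exceed the number of additive quadruples in $A$.\par
Take $A'$ from Theorem \ref{additive}(i), apply part (ii) to it, and denote the resulting progression by $(\frac12D,\phi)$. Let $Q=\phi(\frac12D\cap\Z^r)$. Since $|A'-Q|\leq M^C|A'|$, some translate of $Q$ meets $A'$ in a set $A_0$ with
\[|A_0|\geq M^{-C}|Q|\geq\exp(-C\log^7M)/\delta.\]
We use the progression $(D,\phi)$. Let $P$ be the part of $S$ where $|g_{A_0}|\geq|A_0|/(8M)$. By \eqref{corr}, $|P|\geq\delta/(8M)$. The number $\pi(J)=b_J(g_{A_0})$ of pairs in $A_0$ with difference in $B_J$ is at most $|A_0|n(J)$. So Lemma \ref{basic} gives $\E_J\one_P\lesssim M^2n(J)/|A_0|$, which is the first estimate.\par
Let $\tilde A\subset\frac12D\cap\Z^r$ correspond to $A_0$ and let $Y=\frac12D_J\cap\Z^r$. By \eqref{cover}, $|Y|\geq9^{-r}n(J)$ and $|\tilde A+Y|\leq9^r|Q|$. The equation $v+w=v'+w'$ with $v,v'\in\tilde A$ and $w,w'\in Y$ has at least $|A_0|^2|Y|^2/|\tilde A+Y|$ and at most $|Y|\pi(J)$ solutions. Thus $\pi(J)\geq\exp(-C\log^7M)n(J)/\delta$. Since $b_J(h)\geq\delta^2(8M)^{-4}\pi(J)$, the second estimate follows.\par
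\medskip
Given a progression and $\Lambda\geq1$, we call a level $J$ \emph{regular} if $n(J+\gamma)\leq\Lambda2^{\gamma/2}n(J)$ for all $\gamma\in\N$.

\begin{lem}\label{geometry} Let $H=2\Lambda^2(4r+9)^{r+1}$.\\
(i) If $J$ is regular, $J\leq J'$ and $V_{(J_1,J'_2)}=V_{(J_1',J_2)}=V_{J'}$, then $n(J')\leq Hn(J)$. This applies in particular when $V_J=V_{J'}$.\\
(ii) Let $\mathcal J$ be a finite set of regular levels on which $n\leq n_0$. Then there is a set of at most $2^r$ levels, each of them a join of two elements of $\mathcal J$, such that $n\leq Hn_0$ on this set and every element of $\mathcal J$ lies below one of its members.\end{lem}
\textit{Proof.} (i) Take the least $\gamma\in\N$ with $Q_{J'}\subset Q_{J+\gamma}$. We may assume that $\gamma\geq1$ and, by symmetry, that $|\phi_1(v)|>2^{J_1+\gamma-2}$ for some $v\in Q_{J'}$. Let $k=(J_1,J_2')$. The vector $v$ lies in $V_k$, which has a basis contained in $Q_k$. Rounding coordinates in this basis, we find for each $\theta\in[0,1]$ a point $w_\theta\in\Z^r\cap(\theta v+rD_k)$. We have $|\phi_1|\leq2^{J_1-1}$ on $D_k$. Hence, as $\theta$ runs through the multiples of $(2r+2)2^{1-\gamma}$, the sets $w_\theta+Q_k$ are disjoint. They lie in $(r+2)D_{J'}$, so by \eqref{cover}
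\[2^{\gamma-1}n(J)\leq(4r+9)^{r+1}n(J').\]
On the other hand $n(J')\leq n(J+\gamma)\leq\Lambda2^{\gamma/2}n(J)$. Together these give $2^{\gamma/2}\leq H/\Lambda$, and the assertion follows.\par
(ii) List the maximal elements $J^1,J^2,\ldots$ of $\mathcal J$ so that their first coordinates increase. The second coordinates then decrease. We show by induction on the dimension of $V=V_{J^a\vee J^b}$ that $2^{\dim V}$ levels suffice for $J^a,\ldots,J^b$. Take the least $m\geq a$ with $V_{J^a\vee J^m}=V$. If also $V_{J^m\vee J^b}=V$, then (i) with $J=J^m$ shows that the single level $J^a\vee J^b$ will do. Otherwise $m>a$, and the induction hypothesis applies to both $J^a,\ldots,J^{m-1}$ and $J^m,\ldots,J^b$.

\section{Multipliers from $H^1(\T\times\T)$ to $\ell^1$}

We begin with what is known. Fefferman did not publish his description of the multipliers from $H^1(\T)$ to $\ell^1$; proofs were given by Sledd and Stegenga \cite{SS} and by Szarek and Wolniewicz \cite{SW}. By the Riesz factorization, the same condition characterizes bounded Hankel matrices with nonnegative entries (see \cite{Bonsall}). A version for Hardy martingales is due to Rzeszut \cite{Rz}.\par
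On the bidisc, the inequalities of Paley and Hardy were proved by Oberlin \cite{Oberlin}. Rzeszut and Wojciechowski \cite{RW}, whose paper is the starting point of ours, found multipliers of $H^1(\T\times\T)$ that do not come from one variable results, and they compared the trigonometric and dyadic settings. Pawlewicz \cite{Paw} described the multipliers into $\ell^2$. He also studied the $\ell^1$ problem, on the plane, and expressed the multiplier norm as a supremum over all open sets and all bounded modifications of the symbol.\par
The route through factorization is closed. Limani, Perfekt and Rydhe \cite{LPR} have shown that $H^1(\T\times\T)$ does not even admit weak factorization. Equivalently, there are bounded Hankel matrices on $\N^2$ without a bounded symbol. Such symbols do exist for matrices in the Schatten classes $S^p$, $p<\infty$, by a result of Bampouras and Perfekt \cite{BP}. We show that positivity of the entries is enough to restore the whole one variable picture.

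\begin{thm}\label{main} Let $\lambda:\N^2\to[0,\infty)$ and let $\Gamma_\lambda=(\lambda_{m+n})_{m,n\in\N^2}$ act on $\ell^2(\N^2)$. Then
\[\tfrac14\fef{\lambda}\leq\|\Gamma_\lambda\|\leq\mult{\lambda}\leq C\fef{\lambda}.\]\end{thm}

The difficulty is concentrated in the following statement, proved in Section 4. For $J=(0,0)$ it says that the sum of an admissible family is bounded in $L^2$.

\begin{thm}\label{L2} $\sup_NX_N<\infty$.\end{thm}

Let $L_N$ be the best constant in the Carleson type embedding
\begin{equation}\label{carl}\sum_k\sum_{\xi,\xi'\in B_k}\wh{F_k}(\xi-\xi')|\wh u(\xi)||\wh u(\xi')|\leq L_N\|u\|_2^2\end{equation}
for all admissible families and all $u\in L^2(\T^2)$. Clearly $L_N\leq(N+1)^2$. The reduction to Theorem \ref{L2} takes two lemmas. In them $\mathcal M_1,\mathcal M_2$ are the Hardy--Littlewood maximal operators in $x$ and $y$.

\begin{lem}\label{pairing} Let $h_k,v_k$, $k\leq(N,N)$, be polynomials. Suppose that $\wh{h_k}\geq0$, that $\sum_{k\geq J}b_J(h_k)\leq1$ for all $J$, and that the spectrum of $v_k$ lies in $B_{k+2}$. Then
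\[\sum_k\sum_\xi\wh{h_k}(\xi)|\wh{v_k}(\xi)|\lesssim L_N^{1/2}\|(v_k)\|_{L^1(\ell^2)}.\]\end{lem}
\textit{Proof.} Changing the arguments of the coefficients of $h_k$, we obtain polynomials $h_k'$ such that the left-hand side is at most $\sum\int|h'_kv_k|$. Let $v_k^*(z)$ be the supremum of $|v_k|$ over the dyadic rectangle of shape $k$ containing $z$, and put
\[u=\Bigl(\sum_k (v_k^*)^2\Bigr)^{1/4},\qquad u_k=K_{(k-3)\vee(0,0)}*u.\]
We may assume that $u>0$. The family $F_k=K_{k^-}*|h_k|^2$ is admissible, and differences of frequencies of $u_k$ lie in $B_{k^-}$. Hence \eqref{carl} gives $\sum\|h'_ku_k\|_2^2\leq4L_N\|u\|_2^2$. Since $u_k\gtrsim\E_ku$, Jensen's inequality gives
\[\sum_k\int|v_k|^2u_k^{-2}\lesssim\sum_k\int(v_k^*)^2\,\E_k(u^{-2})=\|u\|_2^2.\]
Thus $\sum\int|h_k'v_k|\lesssim L_N^{1/2}\|u\|_2^2$. Finally, $v_k^*\lesssim(\mathcal M_1\mathcal M_2|v_k|^{1/2})^2$ by Peetre's inequality \cite{Peetre} in each variable. The Fefferman--Stein inequality \cite{FS} in $L^2(\ell^4)$ now yields $\|u\|_2^2\lesssim\|(v_k)\|_{L^1(\ell^2)}$.\par
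\medskip
The next lemma controls an embedding by the sum of its weights. This is the sweep method, used in the dyadic two-parameter setting by Blasco and Pott \cite{BlascoPott}.

\begin{lem}\label{sweep} $L_N\lesssim1+X_N$.\end{lem}
\textit{Proof.} Assume that $\wh u\geq0$. Consider first the pairs in \eqref{carl} for which the first coordinates of $\ell(\xi)$ and $\ell(\xi')$ differ by at most $1$, the larger being $i$. Let $u_i$ be the function of $y$ whose $n$-th coefficient is the $\ell^2$ norm of the $\wh u(\xi)$ with $\xi_2=n$ and $\ell(\xi)_1\in\{i-1,i\}$. By Young's inequality in the first variable, these pairs contribute at most a constant times
\[\sum_j\int_\T\varphi_j|K_j*u_i|^2,\qquad\text{where}\quad\varphi_j(y)=\sum_{l\geq i}\int_\T K_{i+1}(x)F_{(l,j)}(x,y)\,dx.\]
By Lemma \ref{basic}, $\E^2_j\sum_{j'\geq j}\varphi_{j'}\lesssim a_{(i+2,j)}(G_{(i,j)})\lesssim1$. Moreover $|K_j*u_i|\lesssim\E^2_j\mathcal M_2u_i$. The one-parameter dyadic Carleson embedding therefore bounds the displayed sum by $C\|u_i\|_2^2$, and $\sum\|u_i\|_2^2\leq2\|u\|_2^2$. Pairs whose levels are close in the second coordinate are treated in the same way.\par
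For a remaining pair put $k=\ell(\xi)\vee\ell(\xi')$. Its total weight in \eqref{carl} is $\wh{G_k}(\xi-\xi')$, and $\ell(\xi-\xi')$ differs from $k$ by at most $1$ in each coordinate. Let $h_k$ be the part of $G_k$ at frequencies with such levels. Then $\sum_{k\geq J}b_J(h_k)\leq9b_J(G_J)\leq9X_N$. Denote by $P^1_i$ the Fourier projection onto $\{\ell(\xi)_1=i\}$ and by $K^1_i$ the convolution with $K_i$ in $x$, and define $P^2_j$, $K^2_j$ likewise. For $k=(i,j)$ put
\[v_k=P^1_iP^2_ju\cdot\overline{K^1_iK^2_ju}+P^1_iK^2_ju\cdot\overline{K^1_iP^2_ju}.\]
The remaining pairs contribute at most $8\sum_k\sum_\zeta\wh{h_k}(\zeta)\wh{v_k}(\zeta)$. Pointwise,
\[\sum_k|v_k|^2\lesssim(\mathcal M_1\mathcal M_2u)^2\sum_{i,j}|P^1_iP^2_ju|^2+\sum_i(\mathcal M_2P^1_iu)^2\sum_j(\mathcal M_1P^2_ju)^2,\]
so $\|(v_k)\|_{L^1(\ell^2)}\lesssim\|u\|_2^2$. By Lemma \ref{pairing} we arrive at $L_N\lesssim1+(X_NL_N)^{1/2}$.\par
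\medskip
\textit{Proof of Theorem \ref{main}.} Let $\alpha_{d,m}$ and $\beta_d$ be the $\ell^2$-normalized indicators of the integer intervals $[(m-1)d,md)$ and $[\lfloor d/2\rfloor,\lfloor d/2\rfloor+d)$. Then $\alpha_{d,m}*\beta_d\geq\frac12$ on $I(d,m)$. The first inequality follows by testing $\Gamma_\lambda$ on $\beta_{d_1}\otimes\beta_{d_2}$ and the orthonormal vectors $\alpha_{d_1,m_1}\otimes\alpha_{d_2,m_2}$. The second holds because a product of two $H^2$ functions is in $H^1$.\par
For the third, let $h_k$ be the sum of $\lambda_ne_{n+1}$ over $n\in\N^2$ with $\ell(n+1)=k$. Given $J$, take $d_i=\max(2^{J_i-2},1)$. Every frequency $\xi$ of $h_k$, $k\geq J$, has $\xi_i\geq d_i$, and $B_J\subset[-2d_1,2d_1]\times[-2d_2,2d_2]$. Hence $\sum_{k\geq J}b_J(h_k)\leq25\fef{\lambda}^2$. For $f\in H^1(\T\times\T)$ let $v_k$ be the smooth Littlewood--Paley pieces of $e_{(1,1)}f$, with product multipliers equal to $1$ on $\{\ell(\xi)=k\}$ and supported on the adjacent levels. Stein's multiplier theorem for $H^1(\T)$ \cite{Stein}, applied in each variable, and Khintchine's inequality give the standard estimate $\|(v_k)\|_{L^1(\ell^2)}\lesssim\|f\|_1$. By Theorem \ref{L2} and Lemma \ref{sweep} the constants $L_N$ are bounded. We apply Lemma \ref{pairing} and let $N\to\infty$.

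\begin{cor} Let $\lambda\geq0$. The matrix $\Gamma_\lambda$ is bounded if and only if there is $\varphi\in L^\infty(\T^2)$ with $\wh\varphi=\lambda$ on $\N^2$. One can take $\|\varphi\|_\infty\lesssim\|\Gamma_\lambda\|$.\end{cor}
\textit{Proof.} By Theorem \ref{main} the functional $f\mapsto\sum\lambda_n\wh f(n)$ has norm $\lesssim\|\Gamma_\lambda\|$ on $H^1(\T\times\T)$, and we extend it to $L^1(\T^2)$. The converse is clear.

\begin{cor}\label{square} For every $f\in H^1(\T\times\T)$ there is $g\in H^2(\T\times\T)$ with nonnegative coefficients such that $\|g\|_2^2\lesssim\|f\|_1$ and $|\wh f(n)|\leq\wh{g^2}(n)$ for all $n$.\end{cor}
\textit{Proof.} Let $\mathcal K$ be the set of nonnegative sequences on $\N^2$ dominated by some $\alpha*\alpha$ with $\alpha\geq0$, $\|\alpha\|_2\leq1$. It is compact in the topology of pointwise convergence. It is also convex, since $t\,\alpha*\alpha+(1-t)\beta*\beta\leq\rho*\rho$ for $\rho=(t\alpha^2+(1-t)\beta^2)^{1/2}$. If $|\wh f|\notin\mathcal K$, then a finitely supported $\lambda$ separates it from $\mathcal K$, and we may replace $\lambda$ by its positive part. This gives $\sum\lambda_n|\wh f(n)|>\|\Gamma_\lambda\|$, which by Theorem \ref{main} is impossible when $\|f\|_1\leq c$.

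\section{The John--Nirenberg inequality on level sets}

In this section and the next we fix an admissible family $(F_k)$ and real polynomials $f_k$ with $|\wh{f_k}|\leq\wh{F_k}$, and we put $g_J=\sum_{k\geq J}f_k$. We also fix a level $o$ and a dyadic rectangle $R$ of shape $o$. Indices of martingales run between $o$ and $(N,N)$. We write $\Delta^1_i=\E^1_i-\E^1_{i-1}$ for $i>o_1$ and $\Delta^1_{o_1}=\E^1_{o_1}$, define $\Delta^2_j$ in the same way, and put $\Delta_{(i,j)}=\Delta^1_i\Delta^2_j$. Computing $\Delta_\sigma e_\xi$ one finds that
\begin{equation}\label{haar}\Delta_\sigma f(z)=\pm\sum_\xi c_\sigma(\xi)\wh f(\xi)e_\xi(z'),\qquad|c_\sigma(\xi)|\lesssim\omega_\sigma(\xi):=2^{-|\sigma-(\ell(\xi)\vee o)|},\end{equation}
where $z'$ is the lower left corner of the dyadic rectangle of shape $\sigma^-\vee o$ containing $z$.\par
Suppose that $\mathcal F_{(i,j)}$-measurable functions $\psi_{i,j}$ on $R$ satisfy
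\begin{equation}\label{bmo}|\psi_{i,j}|\leq s,\qquad\E^2_j\psi_{i,j+1}=0,\qquad\E^2_j\sum_{j'>j}|\psi_{i,j'}|^2\leq s^2.\end{equation}
Let $S\subset R$ be a set whose sections for fixed $x$ are unions of dyadic intervals of length $2^{-j}$. The martingale John--Nirenberg inequality \cite{Garsia} gives, for each $i$,
\begin{equation}\label{JNclassic}\Bigl|\Bigl\{z\in S:\max_m\Bigl|\sum_{j\leq j'\leq m}\psi_{i,j'}(z)\Bigr|>Ts\Bigr\}\Bigr|\lesssim e^{-cT}|S|.\end{equation}
We need to apply it to an unbounded number of martingales at once, each of them on its own level set of some $\Delta_\sigma g_q$. These sets are not measurable with respect to the past, and this is where progressions come in.

\begin{thm}\label{JN} Let $M\geq X_N+3$ and $\eps\geq1/M$. Suppose that each $\tau$ in a finite set is assigned levels $\sigma=\sigma(\tau)$, $p=p(\tau)$, $q=q(\tau)$ with $\sigma\leq q$, $p\leq q$ and $\sigma_2=p_2$, and that no value of $\sigma$ is taken more than $M$ times. Put
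\[S_\tau=\{z\in R:|\Delta_\sigma g_q(z)|>\eps\}\]
and say that the level $\sigma(\tau)$ is marked at the points of $S_\tau$. For each $\tau$ let functions $\psi^\tau_{i,j}$, $i\leq p_1$, satisfy \eqref{bmo}. Then, for some $T\leq\log^CM$, all $z\in R$ outside a set of measure $|R|/M$ have the following properties.\\
(i) At most $M^C$ levels are marked at $z$.\\
(ii) Let $z\in S_\tau$ and let $\mathcal L$ be any set of levels $\leq p(\tau)$ marked at $z$. There are at most $T$ disjoint intervals $I$ of integers, each with an index $i(I)\leq p_1$, such that
\[\Bigl|\sum_{j\in I'}\psi^\tau_{i(I),j}(z)\Bigr|\leq Ts\quad\text{for every initial segment $I'$ of every $I$.}\]
One of them is $I=(p_2,N]$, with $i(I)=p_1$. Every $(i,j)\in\mathcal L$ satisfies $j\in I$ and $i\leq i(I)$ for some $I$.\end{thm}

\textit{Proof.} We first cover the sets $S_\tau$ by sets to which Lemma \ref{structure} applies. Put $u_\tau=2M\sum c_\sigma(\xi)\wh{g_q}(\xi)e_\xi$, so that $|\wh{u_\tau}|\lesssim M\omega_\sigma\wh{G_q}$. Since $q\geq\sigma$, Lemma \ref{tails}(i) gives
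\[\sum_\xi2^{|(\ell(\xi)\vee\sigma)-\sigma|/2}|\wh{u_\tau}(\xi)|\lesssim M.\]
In particular $|u_\tau(z+w)-u_\tau(z)|\lesssim M\theta^{1/2}$ whenever $|w_i|\leq\theta2^{-\sigma_i}$ for $i=1,2$. For $z\in S_\tau$ we have $|u_\tau(z')|\geq2$ by \eqref{haar}. Hence there are at most $CM^4$ translates of $u_\tau$ such that at each point of $S_\tau$ one of them has modulus at least $1$.\par
Let $\chi$ be the translate of $C|R|K_{o^-}$ to the centre of $R$, so that $\chi\geq1$ on $R$. Denote by $\mathcal H_\tau$ the set of the above translates of $u_\tau$, each multiplied by $\chi$. Since $|\wh\chi|\lesssim|R|\one_{B_o}$, every $h\in\mathcal H_\tau$ satisfies
\[\sum|\wh h(\xi)|\lesssim M,\qquad\|h\|_2^2\lesssim|R|\,b_o(u_\tau),\qquad b_J(h)\lesssim b_J(u_\tau)\quad\text{for }J\geq o.\]
If $p(\tau)\geq J$, then $\wh{G_q}\leq\wh{G_J}$. As $\omega_\sigma\leq1$ and $\sum_\sigma\omega_\sigma\lesssim1$, the sum of $b_{J+\gamma}(u_\tau)$ over such $\tau$ is $\lesssim M^3b_{J+\gamma}(G_J)$. By Lemma \ref{tails}(ii), for $J\geq o$ and $\gamma\in\N$,
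\begin{equation}\label{budget}\sum_{\tau:\,p(\tau)\geq J}\ \sum_{h\in\mathcal H_\tau}b_{J+\gamma}(h)\leq M^C(1+\gamma)^4,\qquad\sum_\tau|S_\tau|\leq\sum_\tau\sum_{h\in\mathcal H_\tau}\|h\|_2^2\leq M^C|R|.\end{equation}
We now remove four sets, each of measure at most $|R|/(4M)$.\par
\textit{Points with many marks.} Let $\Omega$ be the set where more than $M^{C_1}$ levels are marked. We remove all dyadic rectangles $R'\subset R$ with $|R'\cap\Omega|>|R'|/2$. Their union contains $\Omega$ and has measure $\lesssim|\Omega|$, by Doob's inequality in each variable. By \eqref{budget} this is small enough if $C_1$ is large, and (i) follows. Let $\Sigma_J$ be the union of those dyadic rectangles $R'\subset R$ of shape $J$ on which $J$ is a join of two marked levels and for which $|R'\cap\Omega|\leq|R'|/2$. Then
\begin{equation}\label{joins}\sum_J|\Sigma_J|\leq2\sum_J|\Sigma_J\setminus\Omega|\leq2M^{2C_1}|R|.\end{equation}

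\textit{Unstructured remainders.} Fix $\tau$ and $h\in\mathcal H_\tau$, and start with the set $S=\{|h|\geq1\}$, of measure at most $\|h\|_2^2$. As long as $|S|>M^{-C_2}\|h\|_2^2$, apply Lemma \ref{structure} with $M^{C_2}$ in place of $M$ and delete the resulting set $P$ from $S$. This stops after at most $8M^{2C_2}$ steps. We remove what is left of all the sets $S$, which by \eqref{budget} is small enough if $C_2$ is large.\par
The sets $P$ will be called the pieces of $\tau$, and we write $p(P)=p(\tau)$. Each piece comes with a progression and a number $\delta$, and we put $\nu_P(J)=\delta\,n(J)$. By Lemma \ref{structure} and \eqref{budget} there is $T_0\leq\log^CM$ which bounds all the ranks and satisfies
\begin{equation}\label{pieces}\E_J\one_P\leq e^{T_0}\nu_P(J),\qquad\sum_{P:\,p(P)\geq J}\nu_P(J+\gamma)\leq e^{T_0}(1+\gamma)^4.\end{equation}

\textit{Irregular levels.} Take $\Lambda=e^{2T_0}M^{C_3}$ in the definition of regularity. We remove $P\cap\Sigma_J$ whenever $J\leq p(P)$ is not regular for the progression of $P$. For such $J$ we have $\nu_P(J)\leq\Lambda^{-1}\sum_\gamma2^{-\gamma/2}\nu_P(J+\gamma)$. Since $\Sigma_J\in\mathcal F_J$, by \eqref{pieces} the total measure removed is at most
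\[e^{2T_0}\Lambda^{-1}\sum_\gamma2^{-\gamma/2}(1+\gamma)^4\sum_J|\Sigma_J|.\]
By \eqref{joins} this is small enough if $C_3$ is large. We may now use Lemma \ref{geometry} for all pieces with a common $H\leq\exp(\log^CM)$.\par
\textit{Large deviations.} Let $P$ be a piece of $\tau$ and let $J\leq p(P)$ be regular. Apply Lemma \ref{geometry}(ii) to the set of regular $J'$ with $J\leq J'\leq p(P)$ and $n(J')\leq Hn(J)$. We obtain a set $\mathcal C(P,J)$ of at most $2^{T_0}$ levels $k$, with $J\leq k\leq p(P)$ and $\nu_P(k)\leq H^2\nu_P(J)$. For each of them consider
\[Z=\Bigl\{z\in\Sigma_J:\max_{m\leq k_2}\Bigl|\sum_{J_2\leq j\leq m}\psi^\tau_{k_1,j}(z)\Bigr|>Ts\Bigr\}.\]
This set belongs to $\mathcal F_k$, so by \eqref{pieces} and \eqref{JNclassic}
\[|P\cap Z|\leq e^{T_0}\nu_P(k)|Z|\lesssim e^{T_0}H^2e^{-cT}\nu_P(J)|\Sigma_J|.\]
We remove all the sets $P\cap Z$. Summing over $k$, then over $P$ by \eqref{pieces}, and then over $J$ by \eqref{joins}, we bound their total measure by $\exp(\log^CM-cT)|R|$. We also remove the points of $S_\tau$ at which some partial sum of $\sum_{j>p_2}\psi^\tau_{p_1,j}$ exceeds $Ts$ in modulus. Since $\sigma_2=p_2$, these have measure $\lesssim e^{-cT}|S_\tau|$ by \eqref{JNclassic}. Both contributions are small enough if $T$ is a sufficiently high power of $\log M$.\par
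It remains to check (ii) at a point $z\in S_\tau$ which has not been removed. It lies in some piece $P$ of $\tau$. For each $j$ that occurs as a second coordinate in $\mathcal L$, let $J(j)$ be the join of the elements of $\mathcal L$ with second coordinate at most $j$. It is a join of two of them, so $z\in\Sigma_{J(j)}$, and hence $J(j)$ is regular for $P$. The spaces $V_{J(j)}$ increase with $j$. Thus the levels $J(j)$ split into at most $T_0+1$ consecutive groups on which this space is constant. If $J$ and $J'$ are the first and the last level of a group, then $n(J')\leq Hn(J)$ by Lemma \ref{geometry}(i). So $J'\leq k$ for some $k\in\mathcal C(P,J)$, and we take $I=[J_2,J_2']$ and $i(I)=k_1$. Together with $(p_2,N]$ these intervals have the required properties.

\section{The $L^2$ estimate}

We are going to show that $X_N\leq\log^C(X_N+3)$. Theorem \ref{JN} handles martingale differences above a given threshold, so we first have to dispose of the small ones. Below $\eps$ and $\eta$ are powers of $2$ not exceeding $1$.\par
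For a level $\sigma=(i,j)$ and a \emph{time} $l$ with $i\leq l\leq N+1$ put
\[w_{\sigma,l}=\Delta_\sigma g_{(l,j)},\qquad\alpha_\sigma(l)=C\sum_\xi\omega_\sigma(\xi)\wh{G_{(l,j)}}(\xi).\]
Both vanish for $l=N+1$. By \eqref{haar} and Lemma \ref{tails}(i), with a suitable constant in the definition of $\alpha_\sigma$,
\begin{equation}\label{clock}|w_{\sigma,l}-w_{\sigma,l'}|\leq\alpha_\sigma(l)-\alpha_\sigma(l')\quad\text{for }l\leq l',\qquad\sum_{i\leq l}\alpha_{(i,j)}(l)\lesssim1.\end{equation}
Let $\mathcal Q^\eps_\sigma$ consist of $N$ and the times $l<N$ with $\lfloor\alpha_\sigma(l)/\eps\rfloor>\lfloor\alpha_\sigma(l+1)/\eps\rfloor$. Then $|\mathcal Q^\eps_\sigma|\lesssim1/\eps$ and $\mathcal Q^{2\eps}_\sigma\subset\mathcal Q^\eps_\sigma$. If $l^\eps_\sigma$ is the least element of $\mathcal Q_\sigma^\eps$ not smaller than $l$, then $|w_{\sigma,l}-w_{\sigma,l_\sigma^\eps}|\leq\eps$.\par
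Theorem \ref{JN} will be applied to the set $\mathcal T^\eps$ of triples $\tau=(\sigma,t,u)$ with
\[u\in\mathcal Q_\sigma^\eps,\qquad t\in\mathcal Q_\sigma^\eps\cup\{\sigma_1-1\},\qquad o_1\leq t\leq u.\]
We put $q(\tau)=(u,\sigma_2)$, so that $S_\tau=\{z\in R:|w_{\sigma,u}(z)|>\eps\}$. Each $\sigma$ occurs in $\lesssim\eps^{-2}$ triples.\par
Call a family of $\mathcal F_\sigma$-measurable functions $d_{\sigma,l}$ on $R$, $\sigma_1\leq l\leq N$, \emph{$\eps$-simple} if $d_{\sigma,l}$ depends on $l$ only through $l^\eps_\sigma$ and vanishes at $z$ unless $|w_{\sigma,u}(z)|>\eps$ for some $u\in\mathcal Q^\eps_\sigma$, $u\geq l$. Such a family has the following two properties.
\begin{itemize}
\item[(a)] If $d_{\sigma,l}(z)\neq0$, then $z\in S_\tau$ for some $\tau=(\sigma,t,u)$ with $t\geq l$. In particular $\sigma$ is marked at $z$.
\item[(b)] Let $l\leq t$ and suppose that $z\notin S_\tau$ for all $\tau=(\sigma,t',u)$ with $\sigma_2=j$ and $l\leq t'<t$. Then $d_{(i,j),l}(z)=d_{(i,j),t}(z)$ for $i\leq l$, and $d_{(i,j),t}(z)=0$ for $l<i\leq t$.
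\end{itemize}
For (a) take $t=u$. For (b), note that $d_{\sigma,t'}(z)\neq d_{\sigma,t'+1}(z)$ forces $t'\in\mathcal Q_\sigma^\eps$ and $z\in S_{(\sigma,t',u)}$ for some $u$, while a marked level $(i,j)$ with $l<i\leq t$ produces a triple with $t'=i-1$.

\begin{lem}\label{rows} Let $(d_{\sigma,l})$ be $\eps$-simple, with $|d_{\sigma,l}|\leq16\eps$ and $\E^1_{i-1}d_{(i,j),l}=0$ for $i>o_1$. Let $M\geq\max(X_N+3,1/\eps)$. Then the sums $\sum_{i'\leq i}d_{(i',j),l}$, $i\leq l$, are bounded by $C$ everywhere. Outside a set of measure $|R|/M$ they are all bounded by $\eps^{1/2}\log^CM$.\end{lem}
\textit{Proof.} If $d_{\sigma,l}$ is not identically zero, then $\alpha_\sigma(l)>\eps$. By \eqref{clock}, for given $j$ and $l$ there are $\lesssim1/\eps$ such terms. This proves the first assertion and shows that $\sum_i|d_{(i,j),l}|^2\lesssim\eps$.\par
Apply Theorem \ref{JN} to $\mathcal T^\eps$ with the roles of $x$ and $y$ interchanged, with $M^C$ in place of $M$, $p(\tau)=\sigma$ and $s=C\eps^{1/2}$. For $\tau=(\sigma,t,u)$ take $\psi^\tau_{i,j}=d_{(i,j),t}$ if $j=\sigma_2$ and $i\leq t$, and $\psi^\tau_{i,j}=0$ otherwise.\par
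Fix a non-exceptional $z$, as well as $j$ and $l$. If some $d_{(i,j),l}(z)$ is nonzero, then by (a) we can choose $\tau=(\sigma,t,u)$ with $\sigma_2=j$, $z\in S_\tau$ and the least possible $t\geq l$. By (b) it suffices to estimate the partial sums of $\sum_i\psi^\tau_{i,j}(z)$. Let $\mathcal L$ consist of the marked levels $(i,j)\leq\sigma$. By (a), every nonzero term of this sum lies in one of the intervals provided by Theorem \ref{JN}(ii) whose attached index equals $j$. Hence all partial sums are bounded by $T^2s$.

\begin{lem}\label{onevar} Suppose that $F_k$ and $f_k$ depend only on $x$ and vanish for $k_2>0$, that $f_k\geq0$, and that $o_2=0$. Let $v_i$ be equal to $w_{(i,0),i}$ where $\eta/2\leq|w_{(i,0),i}|\leq2\eta$, and to $0$ elsewhere. Then
\[\sum_{i>o_1}\int_Rv_i^2\leq\eta^{1/2}\log^C\Bigl(\frac{X_N+3}{\eta}\Bigr)|R|.\]\end{lem}
\textit{Proof.} We omit the second index. Put $\eps=\eta/8$ and $M=(X_N+3)/\eps$. Let $i>o_1$. If $v_i(z)\neq0$, then $|w_{i,u}(z)|>\eps$ for the first $u\in\mathcal Q_i^\eps$; let $u_i(z)$ be the last $u\in\mathcal Q_i^\eps$ with this property. The function $u_i$ is $\mathcal F_{i-1}$-measurable, because all $|w_{i,u}|$ are. Where $v_i\neq0$ we have $|w_{i,u_i+1}|\leq2\eps\leq|v_i|/2$.\par
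The functions $d_{i,l}=v_i\one_{\{l\leq u_i\}}$, completed by zeros, satisfy the assumptions of Lemma \ref{rows}. With $U_l=\sum_{i\leq l}d_{i,l}$ we obtain
\[\frac12\sum_i\int_Rv_i^2\leq\sum_i\int_Rv_i\,(w_{i,i}-w_{i,u_i+1})=\sum_l\int_Rf_lU_l\leq\int_RY\max_l|U_l|,\]
where $Y=\sum_{l\geq o_1}\E_lf_l$. By Lemma \ref{rows}, $\int_R\max_l|U_l|^2\leq\eta|R|\log^CM$. By Lemma \ref{basic}(i) we have $\E_lg_l\lesssim1$, so $\int_RY^2\leq2\sum_l\int_R\E_lf_l\cdot\E_lg_l\lesssim|R|$. The Cauchy--Schwarz inequality completes the proof.\par
\medskip
We return to two variables and take $f_k=\kappa F_k$, where $\kappa>0$ is a small absolute constant. For $i\leq l$ put
\[W^l_{i,j}=\sum_{i'\leq i}w_{(i',j),l}=\E^1_i\Delta^2_jg_{(l,j)}.\]
By \eqref{clock} for $f_k=F_k$, we have $|W^l_{i,j}|\leq1$ if $\kappa$ is small. Using a smooth dyadic partition of unity, write $t=\sum_\eta\Phi_\eta(t)$ for $|t|\leq1$. Here $\Phi_\eta$ is odd, has Lipschitz constant $\lesssim1$, satisfies $|\Phi_\eta(t)|\leq|t|$, and vanishes unless $\eta/2\leq|t|\leq2\eta$.

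\begin{lem}\label{small} For every $l$ the functions $\psi_{i,j}=\Phi_\eta(W^l_{i,j})$, $i\leq l$, satisfy \eqref{bmo} with $s=\eta^{1/4}\log^C((X_N+3)/\eta)$.\end{lem}
\textit{Proof.} The first condition is clear, and the second holds because $\Phi_\eta$ is odd. For the third, fix $x$ and $i$ and consider the nonnegative polynomials
\[f'_j(y)=\sum_{l'\geq l}\E^1_if_{(l',j)}(x,y).\]
The average of the $n$-th character over an interval of length $2^{-i}$ has modulus at most $\min(1,2^i/|n|)\lesssim\wh\mu(n)$, where $\mu=\sum_{\gamma\geq0}2^{-\gamma}K_{i+\gamma}$. Hence the coefficients of $f_j'$ are dominated by those of the doubly positive polynomials
\[F_j'(y)=C\kappa\sum_{l'\geq l}\int_\T\mu(x')F_{(l',j)}(x',y)\,dx'.\]
Since $i\leq l$, Lemma \ref{tails}(i) shows that the coefficients of $\sum_{j'\geq j}F'_{j'}$ in $[-2^{j-1},2^{j-1}]$ add up to at most
\[C\kappa\sum_\gamma2^{-\gamma}a_{(l+\gamma+1,j)}(G_{(l,j)})\leq C\kappa\sum_\gamma2^{-\gamma}(\gamma+2)\leq1.\]
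So $(F'_j)$ is an admissible family in one variable. As $W^l_{i,j}(x,\cdot)=\Delta^2_j\sum_{j'\geq j}f'_{j'}$, the third condition is Lemma \ref{onevar} for this family and an arbitrary dyadic interval.\par
\medskip
\textit{Proof of Theorem \ref{L2}.} Put $Y_l=\sum_{j\geq o_2}\E_{(l,j)}f_{(l,j)}$ and $Y=\sum_{l\geq o_1}Y_l$. Then
\[U_l:=\E^1_l\sum_{l'\geq l}Y_{l'}=\sum_jW^l_{l,j}\qquad\text{and}\qquad\int_RY^2\leq2\sum_l\int_RY_lU_l\leq2\int_RY\max_lU_l.\]
Thus
\begin{equation}\label{energy}\int_RY^2\leq4\int_R\max_lU_l^2.\end{equation}

\textit{Claim.} If $M\geq(X_N+3)/\eta$, then outside a set of measure $\lesssim|R|/M$
\[\max_l\Bigl|\sum_j\Phi_\eta(W^l_{l,j})\Bigr|\leq\eta^{1/4}\log^CM.\]

Let $w^\eps_{\sigma,l}=w_{\sigma,u}\one_{\{|w_{\sigma,u}|>\eps\}}$, where $u=l_\sigma^\eps$, and let $W^{l,\eps}_{i,j}=\sum_{i'\leq i}w^\eps_{(i',j),l}$. We have $|w^\eps_{\sigma,l}-w_{\sigma,l}|\leq2\eps$. The families $w^\eps$ and $w^\eps-w^{2\eps}$ are $\eps$-simple, and the latter satisfies the assumptions of Lemma \ref{rows}. Apply that lemma for each $\eps\leq1/M$, with $1/\eps$ in place of $M$, and sum the telescoping series. Outside a set of measure $2|R|/M$ we get
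\begin{equation}\label{approx}|W^l_{i,j}-W^{l,\eps}_{i,j}|\leq C\eps^{1/3}\quad\text{for all }\eps\leq1/M\text{ and all }i\leq l,\ j.\end{equation}
First choose $\eps_1\geq M^{-C}$ for which this error is less than $\eta/2$. If $\Phi_\eta(W^l_{i,j}(z))\neq0$ for some $i$ and $l$, then $W^{l,\eps_1}_{i,j}(z)\neq0$, so a level with second coordinate $j$ is marked at $z$ by $\mathcal T^{\eps_1}$. By Theorem \ref{JN}(i), outside a set of measure $|R|/M$ there are at most $M^{C_1}$ such $j$.\par
Now choose $\eps\in[M^{-C},\eps_1]$ for which the error in \eqref{approx} is at most $M^{-C_1-1}$. Apply Theorem \ref{JN} to $\mathcal T^\eps$, with $M^C$ in place of $M$, taking for $\tau=(\sigma,t,u)$
\[p(\tau)=(t,\sigma_2),\qquad\psi^\tau_{i,j}=\Phi_\eta(W^t_{i,j}),\]
and $s$ from Lemma \ref{small}. Fix a time $l$ and a point $z$ outside all the exceptional sets. If $z$ lies in no $S_\tau$ with $t\geq l$, then all $W^{l,\eps}_{l,j}(z)$ vanish by (a), and so does the sum in the Claim. Otherwise take such a $\tau$ with the least $t$, and let $\mathcal L$ consist of all levels $\leq p(\tau)$ marked at $z$. By (b), $W^{l,\eps}_{l,j}(z)=W^{t,\eps}_{t,j}(z)$ for every $j$.\par
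If $j$ belongs to none of the intervals $I$ of Theorem \ref{JN}(ii), then no $(i,j)$ with $i\leq t$ is marked. Hence this common value is $0$ and $\Phi_\eta(W^l_{l,j}(z))=0$. If $j\in I$, then no $(i,j)$ with $i(I)<i\leq t$ is marked, so the common value is $W^{t,\eps}_{i(I),j}(z)$. By \eqref{approx},
\[\bigl|\Phi_\eta(W^l_{l,j}(z))-\psi^\tau_{i(I),j}(z)\bigr|\lesssim M^{-C_1-1},\]
and the left-hand side is nonzero for at most $M^{C_1}$ values of $j$. The sum in the Claim is therefore at most $T^2s+C/M$. Since $1/M\leq\eta$, the Claim is proved.\par
Let $M_0\geq X_N+3$. Using the Claim with $M=M_0/\eta$ and summing over $\eta$, we find that $\max_lU_l\leq\log^CM_0$ outside a set of measure $\lesssim|R|/M_0$. As $M_0$ is arbitrary, \eqref{energy} gives
\[\frac1{|R|}\int_RY^2\leq\log^C(X_N+3).\]
This holds for all dyadic $R$ of shape $o$, and $\sum_R|R|\sup_RK_o\lesssim1$. Hence the same bound holds for $\int K_oY^2$, whichever translate of the dyadic grid is used. By convexity it also holds for the average $\overline Y$ of $Y$ over all translates. The average of $\E_k$ is the Fourier multiplier
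\[\prod_{i=1,2}\Bigl(\frac{\sin(\pi2^{-k_i}\xi_i)}{\pi2^{-k_i}\xi_i}\Bigr)^2,\]
which is $\gtrsim1$ on $B_k$. So the coefficients of $\overline Y$ dominate those of $cG_o$, and
\[b_o(G_o)\lesssim b_o(\overline Y)\lesssim\int K_o\overline Y^2\leq\log^C(X_N+3).\]
Taking the supremum over $o$ and over admissible families, we obtain $X_N\leq\log^C(X_N+3)$. Since $X_N$ is finite, it is bounded by an absolute constant.

\section{Multipliers from $H^1(\delta\times\delta)$ to $\ell^1$}

Let $r_1,r_2,\ldots$ be the Rademacher functions. The Walsh functions of two variables, $\prod_{i\in A}r_i(x)\prod_{j\in B}r_j(y)$, are indexed by pairs of finite sets of positive integers. The dyadic product Hardy space $H^1(\delta\times\delta)$ is normed by $\|(\Delta_\sigma f)_{\sigma\in\N^2}\|_{L^1(\ell^2)}$, where now $o=(0,0)$. For $a,b\in\N$, an \emph{$(a,b)$-block} is the set of all pairs $(A,B)$ with prescribed nonempty intersections $A\cap(a,\infty)$ and $B\cap(b,\infty)$. In the Paley ordering these are the cells of the grid with sides $2^a$ and $2^b$ that do not touch the axes, so they play the role of the cells in $\fef{\cdot}$.\par
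The example below is of Carleson's type \cite{Carleson}. The device of two depth-first orders of a tree, combined with a critical branching process, appears in \cite{LPR}. The point here is that on the Cantor group it yields nonnegative coefficients.

\begin{thm}\label{walsh} For every $n\geq1$ there is a Walsh polynomial $f$ with nonnegative coefficients such that, for all $a,b$, the squares of the sums of $\wh f$ over the $(a,b)$-blocks add up to at most $2$, while $\wh f$ has norm at least $(n/2)^{1/2}$ as a multiplier from $H^1(\delta\times\delta)$ to $\ell^1$.\end{thm}
\textit{Proof.} Take the full binary tree of height $n$. Number its vertices $1,2,\ldots$ in depth-first order, parents before children, in two ways: $\pi$ visits left subtrees first and $\pi'$ visits right subtrees first. The variables $\rho_v=r_{\pi(v)}(x)r_{\pi'(v)}(y)$ are independent signs. Put
\[f=\sum_{v\text{ a leaf}}\rho_v\prod_{u\prec v}\frac{1+\rho_u}2,\]
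where $u\prec v$ means that $u$ is a proper ancestor of $v$. This polynomial has $4^n$ coefficients equal to $2^{-n}$, so $\sum\wh f^{\,2}=1$.\par
The summand of $v$ is a martingale difference of level $(\pi(v),\pi'(v))$. Hence the square function of $f$ is supported on the event that some leaf has $\rho_u=1$ for all its proper ancestors. The probability $p_n$ of this event satisfies $p_0=1$ and $p_{n+1}=p_n-p_n^2/2$, so $p_n\leq2/n$. By the Cauchy--Schwarz inequality $\|f\|_{H^1(\delta\times\delta)}\leq(2/n)^{1/2}$. Testing the multiplier $\wh f$ on $f$ gives the lower bound.\par
Now fix $a,b$. Only the leaves with $\pi(v)>a$ and $\pi'(v)>b$ meet the $(a,b)$-blocks, and different leaves meet different blocks. Suppose that such a leaf has $m$ ancestors $u$ with $\pi(u)\leq a$ and $\pi'(u)\leq b$. Then it meets $2^{n-m}$ blocks, with sum $2^{m-n}$ in each, and so contributes $2^{m-n}$. Take a leaf for which $m$ is largest. If $m\geq1$, one of these ancestors $u$ has depth at least $m-1$. A leaf outside the subtree of $u$ precedes $u$ in one of the two orders, so it does not contribute. In any case at most $2^{n-m+1}$ leaves contribute, and the total is at most $2$.

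\section{Remarks and open questions}

The argument of Sections 3 and 4 distinguishes $\T^2$ from the Cantor group in Theorem \ref{additive}(ii). In a general abelian group the progression there has to be enlarged by a finite subgroup. Such a subgroup can grow at arbitrarily many well separated levels, which is what happens along a branch of the tree in Theorem \ref{walsh}. In $\Z^2$ every substantial growth between two regular levels uses up one dimension of $V_J$, by Lemma \ref{geometry}(i).\par
The strength of Sanders' bound matters for our proof. We obtain $X_N\leq\log^C(X_N+3)$, and a rank bounded by a large power of the doubling constant would give an inequality with no content. It would be interesting to have a proof of Theorem \ref{main} that avoids Freiman type theorems, or an explicit construction of the function $g$ in Corollary \ref{square}.\par
We do not know whether Theorem \ref{main} holds on the polydisc of dimension three or more. In Theorem \ref{JN} a martingale is cut at $p_2$ into an initial part, where progressions are used, and a final part, where the classical inequality applies. With two martingale directions there are also mixed parts, lying below $p$ in one coordinate and above it in the other, and the estimate \eqref{budget} says nothing about them.

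\end{document}
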